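\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\sA}{\mathcal{A}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bGa}{\mathbf{\Gamma}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\renewcommand{\Vec}{\operatorname{Vec}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\num}{{\operatorname{num}}}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
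\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[lemma]{Remark}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{On the realisations of a numerical motive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sA$ be a rigid tensor category with a realisation in super vector spaces over a field $L$ of characteristic $0$. Kahn proved that its numerical quotient $\sA/\sN$ is Schur-finite, hence has integral multiplicities. We prove that $\sA/\sN$ has a realisation over the same field $L$. No sign conjecture or finite generation is assumed. Gradings are inherited too if $L$ is algebraically closed, but not in general. It follows that numerical motives over $\C$ form a neutral super-Tannakian category over $\Q$, and that over any field numerical equivalence is the homological equivalence of some Weil cohomology with coefficients in $\bar\Q$.
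\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

This article is about what remains of a cohomology theory when one passes to numerical equivalence. As in \cite{kahn}, the question is treated for abstract tensor categories, and motives come in as an application.

Let $\sA$ be a rigid tensor category over $K=\End(\1)$, with a realisation $H:\sA\to\Vec_L^\pm$, and let $\bar\sA=\sA/\sN$ be its numerical quotient. Kahn's theorem \cite[Th. 4.6]{kahn} says that $\bar\sA$ is Schur-finite, so that its multiplicities are integers. By Deligne's theorem \cite{del02}, $\bar\sA$ then has a realisation over $\bar K$ \cite[Rk. 4.7]{kahn}. This argument loses the field of coefficients of $H$, and its grading if it has one. All that is retained of $L$ is a divisibility property of the multiplicities \cite[Prop. 4.10 a)]{kahn}. We prove the following (Theorem \ref{main} and Corollary \ref{cmain}).

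\begin{itemize}
\item $\bar\sA$ has a realisation $\bar H$ \emph{over $L$}, and even over the residue field of any valuation of $L$ trivial on $K$.
\item If $H$ is $\Z$-graded, then $\bar\sA$ has a $\Z$-graded realisation $\bar H$ over $\bar K$, with $\dim\bar H^i(M)\le\dim H^i(M)$ for all $M$ and $i$.
\end{itemize}

One would like to keep the field and the grading at the same time. This is impossible in general, over any field which has a quadratic extension (Proposition \ref{counter}).

For pure motives over a subfield of $\C$, the first statement yields a motivic Galois supergroup over $\Q$ for the whole category of numerical motives. The second yields, over any field, a Weil cohomology for which homological and numerical equivalence agree (Theorem \ref{mot}).

The closest earlier result is due to Andr\'e and Kahn \cite{aknote}. If the sign conjecture holds for all objects, then $\sA/\ker H\to\bar\sA$ has a tensor section by \cite{ak} or O'Sullivan \cite{os}, and one composes it with $H$. Without this conjecture there may be objects with $H(M)\ne0$ which vanish in $\bar\sA$, and no section need exist. Bondarko \cite{bondarko} has shown that numerical motives are finite-dimensional if the realisation of mixed motives is conservative. O'Sullivan's super-Tannakian hull \cite{hull} is unconditional, but it is the analogue of a field of fractions, whereas $\bar\sA$ is that of a residue field. Finally, integrality of the multiplicities does not by itself imply Schur-finiteness, as del Padrone showed \cite{delp}.

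Our proof modifies $H$ by alternating two operations. The first is reduction along a lattice over a valued field. The difficulty is to do this without enlarging the residue field, and it is solved in Section \ref{s2} with Kempf's theorem \cite{kempf}. The second is the Duflo--Serganova construction \cite{ghss}, which lowers the dimension. Heidersdorf and Weissauer \cite{hw} have used it to obtain fibre functors on semi-simple quotients attached to $GL(m|n)$. In Section \ref{s3} we show that, when neither operation can make progress over the ground field, the realisation kills $\sN$. Working over valued fields also allows us to treat the objects of $\sA$ one at a time, by transfinite induction (Section \ref{s4}).

\subsection*{Terminology and notation}
Fields of coefficients have characteristic $0$, and valuation rings contain $\Q$. The trivial valuation is allowed. A \emph{rigid $K$-category} is an essentially small additive $K$-linear rigid symmetric monoidal category with $\End(\1)=K$. Its ideal $\sN$ consists of the $f:M\to N$ such that $\tr(gf)=0$ for all $g:N\to M$. It is the largest proper tensor ideal \cite[\S 7]{ak}. A \emph{realisation over} an extension $L$ of $K$ is a $K$-linear tensor functor to the category $\Vec_L^\pm$ of finite-dimensional super vector spaces.

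We fix an integer $r\ge0$. The word \emph{graded} refers to the group $\Z^r\times\Z/2$, whose last factor governs the sign rule. Thus $r=0$ is the case of super vector spaces. A \emph{$\Z$-graded} space is a graded space for $r=1$ in which the parity is that of the degree.

\section{Tensor systems and their specialisations}\label{s1}

Let $V=(V_i)_{i\in I}$ be a family of finite-dimensional graded vector spaces over a field $F$. A word $w$ in the letters $i,i^*$ ($i\in I$) determines a tensor product $V^w$ of the spaces $V_i$ and $V_i^*$. We write $w^*$ for the dual word. The empty word gives $V^\emptyset=F$.

\begin{defn}
a) A \emph{tensor system} $B$ on $V$ is a family of $\Q$-subspaces $B(w)\subseteq V^w$, consisting of tensors of degree $0$, which contains $1\in F$ and the identities $1_{V_i}\in V_i\otimes V_i^*$ and is stable under tensor products, permutations and contractions. We write $B^\pm$ for the tensor system generated by $B$ and the parity operators of the $V_i$.\\
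b) Let $(\sO,\fm)$ be a valuation ring of $F$ containing the ring $B(\emptyset)$. A tensor $z\in B(w)$ is \emph{negligible} if $\langle z,z'\rangle\in\fm$ for all $z'\in B(w^*)$.
\end{defn}

Negligible tensors are stable under sums, permutations, contractions and tensor products with elements of $B$. They remain negligible in the $\sO$-span of $B$.

\begin{defn}\label{dspec}
With this notation, let $\kappa=\sO/\fm$. A \emph{specialisation} of $(B,\sO)$ consists of a valued extension $(F',\sO')$ of $(F,\sO)$ \emph{with the same residue field $\kappa$}, graded free $\sO'$-modules $W_i$ of finite rank, and $F$-linear maps of degree $0$
\[p_i:V_i\to W_i\otimes F',\qquad p_{i^*}:V_i^*\to W_i^*\otimes F'.\]
Writing $p$ for any tensor product of these maps, we require that
\begin{enumerate}
\item $p(B(w))\subseteq W^w$ for all $w$;
\item the reductions $\bar p:B(w)\to \bar W^w$, where $\bar W_i=W_i\otimes\kappa$, preserve the identities and commute with contractions.
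\end{enumerate}
The specialisation is \emph{numerical} if $\bar p$ kills all negligible tensors.
\end{defn}

The maps $\bar p$ automatically commute with tensor products and permutations. So $\bar p(B)$ is a tensor system on $\bar W$. As $\bar p$ preserves the identities, $p_i\circ{}^tp_{i^*}$ is an automorphism of $W_i$. Hence, in each degree $\gamma$,
\begin{equation}\label{eqdim}
\dim \bar W_i^\gamma\le\dim V_i^\gamma.
\end{equation}

\begin{lemma}\label{lcomp}
Let $(\sO_1,\fm_1)$ be a valuation ring of $F$ containing $\sO$. Let $p$ be a specialisation of $(B,\sO_1)$ and $q$ a specialisation of $(\bar p(B),\sO/\fm_1)$. Then $(B,\sO)$ has a specialisation with reduction $\bar q\bar p$. It is numerical if $q$ is.
\end{lemma}

\begin{proof}
Say $q$ is defined over the extension $(F_2,\sO_2)$ of $(\sO_1/\fm_1,\sO/\fm_1)$. Enlarge the valued field over which $p$ is defined to a valued field $(F',\sO_1')$ with residue field $F_2$. The inverse image $\sO'\subseteq\sO'_1$ of $\sO_2$ is a valuation ring of $F'$ which extends $\sO$ and has residue field $\kappa$. Lift the matrices of $q$ to $\sO'_1$, degree by degree, and compose with $p$. This is the required specialisation. The last claim holds because $\bar p$ sends negligible tensors of $(B,\sO)$ to negligible tensors of $(\bar p(B),\sO/\fm_1)$.
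\end{proof}

An odd element $x=(x_i)$ of the Lie superalgebra $\prod\End(V_i)$ is called \emph{homological} if the $x_i^2$ are semi-simple. The next lemma is the Duflo--Serganova construction in the present language.

\begin{lemma}\label{lds}
Suppose that $I$ is finite and that $B$ is annihilated by a homogeneous homological element $x\ne0$. Then $(B,F)$ has a specialisation with $\sum\dim\bar W_i<\sum\dim V_i$.
\end{lemma}

\begin{proof}
We have $V_i=\ker x_i^2\oplus\im x_i^2$. On the second summand $x_i$ is invertible. The first is a complex, which is the sum of its homology $W_i$ and a contractible complex. So there are a graded $x_i$-stable decomposition $V_i=W_i\oplus Z_i$ with $x_iW_i=0$ and an odd operator $h_i$ such that $e_i=x_ih_i+h_ix_i$ is the projector on $Z_i$. Some $Z_i$ is nonzero. Take $F'=F$, and let $p_i,p_{i^*}$ be the projections on $W_i,W_i^*$. Then $p$ preserves the identities and $px=0$.

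Let $\partial$ be the contraction of a factor $V_i$ of $V^w$ with a factor $V_i^*$, and let $e_i,h_i$ act on that factor $V_i$. By the sign rule, $e_i=xh_i+h_ix$ on $V^w$. For $z\in B(w)$ we get
\[p\partial z-\partial pz=p\partial e_iz=p\partial xh_iz=px\partial h_iz=0.\qedhere\]
\end{proof}

\section{Rational lattices}\label{s2}

Let $R=\R((\tau^\Delta))$ be the field of Hahn series on a divisible ordered group $\Delta$. It is real closed, and its Cauchy nets converge. By Hahn's theorem, every ordered abelian group embeds in such an $R$.

Let $F$ be a valued field with value group $R$. A \emph{lattice} $P$ in a finite-dimensional $F$-vector space $V$ is the span of a basis over the valuation ring. For a mixed tensor or a multivector $z$, we write $v_P(z)$ for the least valuation of its coordinates in such a basis. A basis $(e_i)$ of $V$ is \emph{orthogonal} for $P$ if $v_P(\sum a_ie_i)=\min(v(a_i)+v_P(e_i))$. By the theory of elementary divisors, two lattices have a common orthogonal basis.

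We shall use three known facts.

\begin{itemize}
\item[(A)] If $F$ is maximally complete, every $R$-valued ultrametric norm on $V$ has an orthogonal basis (cf. \cite[Prop. 12.1]{hhm}), hence is of the form $v_P$.
\item[(B)] If $F$ is henselian, every subset of $R^n$ which is definable with parameters in the valued field $F$ is definable in the ordered group $R$. This follows from elimination of field quantifiers in residue characteristic $0$; see \cite{pas} and \cite[\S 5]{vdd}.
\item[(C)] Let $z\ne0$ be a mixed tensor on $\kappa^n$ which is unstable for $GL_n$. Kempf \cite[Th. 3.4 and 4.2]{kempf} attaches to the line $\kappa z$ a canonical decreasing $\Z$-filtration of $\kappa^n$, compatible with extensions of $\kappa$. In any basis which splits it, its vector of weights $\lambda\in\Z^n$ is a positive multiple of the point nearest to $0$ in the convex hull of the weights of $z$.
\end{itemize}

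The following proposition is proved by projecting a point of a Bruhat--Tits building on a smaller building. The idea is familiar from the tensor product theorem for Harder--Narasimhan filtrations; compare \cite{cornut}. Since our valuations have arbitrary rank, we give the details.

\begin{prop}\label{pdesc}
Let $F\subseteq\Omega$ be valued fields with value group $R$, with $F$ maximally complete. Let $V$ be an $F$-vector space of dimension $n$, graded by a finitely generated abelian group, and let $X$ be a lattice in $V\otimes\Omega$. Then there is a graded lattice $P$ in $V$ such that
\[v_P(z)\ge v_X(z)\]
for every homogeneous $z\in V^{\otimes a}\otimes (V^*)^{\otimes b}$ and all $a,b\ge0$.
\end{prop}

\begin{proof}
For two lattices $P,X$ over $\Omega$ with a common orthogonal basis $(f_i)$, put
\[\xi_i=v_X(f_i)-v_P(f_i),\qquad D(P,X)=|\xi|^2=\sum\xi_i^2\in R.\]
The minimum and the maximum of $v_X-v_P$ on nonzero $k$-vectors are the sums of the $k$ smallest and of the $k$ largest $\xi_i$. So $\xi$ is well defined up to order. We identify lattices over $F$ with their extensions to $\Omega$, and proceed in three steps.

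1) \emph{A convexity inequality.} Let $P,P'$ be graded lattices in $V$. Choose a common homogeneous orthogonal basis $(e_i)$, scaled so that $v_P(e_i)=a_i$ and $v_{P'}(e_i)=-a_i$. Let $P''$ be the lattice spanned by the $e_i$. We claim that
\begin{equation}\label{eqcn}
D(P,X)+D(P',X)\ge 2D(P'',X)+\tfrac12D(P,P').
\end{equation}

Let $(f_i)$ be a basis of $P''$ over the valuation ring of $\Omega$ which is orthogonal for $X$. Order it so that the numbers $\rho_i=v_X(f_i)$ decrease. These properties persist if we subtract an integral multiple of $f_i$ from $f_j$ for $j>i$. By Gaussian elimination, after renumbering the $e_i$, we may therefore suppose the matrix of $(f_i)$ in $(e_i)$ unitriangular.

For $S\subseteq\{1,\dots,n\}$, the coefficient of $\bigwedge_Se_i$ in $f_S=\bigwedge_Sf_i$ is then $1$. Hence
\[\sum_{i\in S}(\rho_i-a_i)\le v_X(f_S)-v_P(f_S),\]
with equality for $|S|=n$. So $\rho-a$ is majorised by the vector $\xi$ of $(P,X)$, and summation by parts gives $|\rho-a|^2\le D(P,X)$. Similarly $|\rho+a|^2\le D(P',X)$. Since $D(P'',X)=|\rho|^2$ and $D(P,P')=4|a|^2$, this proves \eqref{eqcn}.

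2) \emph{The function $D(-,X)$ has a minimum on the graded lattices of $V$.} Fix one such lattice $P_0$. Write $X=g_0P_0$ and $P=gP_0$, where $g$ runs through the graded automorphisms of $V$. The sum of the $k$ smallest $\xi_i$ is the least valuation of a $k\times k$ minor of $g_0^{-1}g$. These minors are polynomials in $g$ whose coefficients span a finite-dimensional $F$-subspace of $\Omega$. By (A), applied to this subspace, their valuations are minima of valuations of polynomials over $F$. By (B), the set of values of $D(-,X)$ is then a semi-algebraic subset of $R_{\ge0}$. It therefore has an infimum $\delta\in R$.

For $\epsilon>0$ in $R$, choose $P_\epsilon$ with $D(P_\epsilon,X)\le\delta+\epsilon^2$. By \eqref{eqcn}, $D(P_\epsilon,P_{\epsilon'})\le2(\epsilon^2+\epsilon'^2)$. So the norms $v_{P_\epsilon}$ converge uniformly on $V-\{0\}$ as $\epsilon\to0$. By (A), their limit is $v_P$ for a graded lattice $P$. Using common orthogonal bases of $P$ and $P_\epsilon$, we see that the convergence is also uniform on the exterior powers of $V\otimes\Omega$. Hence $D(P,X)=\delta$.

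3) \emph{This lattice has the required property.} Otherwise, after scaling, there is a homogeneous $z$ with $v_P(z)=0<v_X(z)$. Let $\bar z\ne0$ be its reduction, a tensor on the reduction $\bar P$ of $P$. Let $(f_i)$ be a basis of $P$ over the valuation ring of $\Omega$ which is orthogonal for $X$, and put $\xi_i=v_X(f_i)$. Every weight $\mu\in\Z^n$ of $\bar z$ in the basis $(\bar f_i)$ satisfies
\begin{equation}\label{eqpos}
\langle\mu,\xi\rangle\ge v_X(z)>0.
\end{equation}
So $0$ is not in the convex hull of the weights, and $\bar z$ is unstable. Kempf's filtration of $\bar P$ is defined over the residue field of $F$. It is graded, because it is canonical and $\bar z$ is homogeneous.

We may change $(f_i)$ by any invertible integral matrix which preserves the flag defined by the decreasing values of $\xi$. Since two flags have a common splitting, we may suppose that $(\bar f_i)$ splits Kempf's filtration, with weights $\lambda_i$. By (C) and \eqref{eqpos}, $\langle\lambda,\xi\rangle>0$.

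Choose also a homogeneous basis $(e_i)$ of $P$, defined over $F$, whose reduction splits the filtration with the same weights. For $s\in R$, let $P_s$ be the graded lattice of $V$ for which $(e_i)$ is orthogonal and $v_{P_s}(e_i)=s\lambda_i$. Write $f_j=\sum a_{ij}e_i$. Then $v(a_{ij})\ge0$, with strict inequality if $\lambda_i<\lambda_j$, and the same holds for the inverse matrix. So, for $s>0$ small enough, $(f_i)$ is orthogonal for $P_s$ and $v_{P_s}(f_i)=s\lambda_i$. For small $s>0$ we obtain
\[D(P_s,X)=|\xi-s\lambda|^2<|\xi|^2=D(P,X),\]
a contradiction.
\end{proof}

Suppose now that $V=(V_i)$ is a finite family. Choosing homogeneous bases, write $V_i=U_i\otimes_\Q F$. Let
\[\bGa=\prod GL(U_i),\qquad \Gamma=\prod GL(U_i^+)\times GL(U_i^-)\]
be the general linear supergroup over $\Q$ and its even part. By the first fundamental theorem of invariant theory, in its super form \cite{sergeev,br}, the $\bGa$-equivariant maps $U^{w'}\to U^{w}$ are spanned by composites of permutations, contractions and insertions of identities. By its classical form, the same holds for $\Gamma$ if we also allow the parity operators. We shall use this to pass from tensor systems to equivariant algebras, as O'Sullivan does in \cite{os,hull}.

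\begin{cor}\label{clat}
Let $E$ be a tensor system on a finite family $V$ over any field $F$. Suppose that $E=E^\pm$ and that $E(\emptyset)$ is a valuation ring $\sO$ of $F$. Then $(E,\sO)$ has a numerical specialisation in which the $W_i$ are graded lattices in the $V_i\otimes F'$ and the maps $p$ are the inclusions.
\end{cor}

\begin{proof}
Let $C_0\subseteq F[\Gamma]$ be the $\Q$-span of the functions $g\mapsto\langle\phi,gz\rangle$, where $z\in E(w)$ and $\phi\in(U^w)^*$. It is an $\sO$-algebra. The functions with $z$ negligible span an ideal $J\supseteq\fm$. As a $\Gamma$-module, $J$ is a quotient of a sum of modules $(U^w)^*$, indexed by the negligible tensors. Since $\Gamma$ is reductive, every invariant of $J$ is a sum of terms $\langle\phi,z\rangle$ with $\phi$ invariant and $z$ negligible. By the first fundamental theorem, these terms lie in $\fm$. So $1\notin J$.

Hence there is a valuation ring of the field $F(\Gamma)$ which contains $C_0$ and whose maximal ideal contains $J$. It extends $\sO$. Embed $F(\Gamma)$ in an algebraically closed, maximally complete valued field $\Omega$ whose value group is a field $R$ as above. Let $g\in\Gamma(\Omega)$ be the generic point, and let $X$ be the image under $g^{-1}$ of the lattice spanned by $\bigoplus U_i$. Then $v_X(z)\ge0$ for all $z$ in $E$, and $v_X(z)>0$ if $z$ is negligible.

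Let $F'$ be maximal among the subfields of $\Omega$ which contain $F$ and have the same residue field. Its value group is $R$. Indeed, a missing value can be added without changing the residue field, by adjoining a radical if a nonzero multiple of it is a value of $F'$, and any element with that value otherwise. The field $F'$ is also henselian. A pseudo-Cauchy sequence without a pseudo-limit in $F'$ would thus be of transcendental type, and a pseudo-limit in $\Omega$ would generate a proper immediate extension \cite[\S 4]{vdd}. So $F'$ is maximally complete.

It remains to apply Proposition \ref{pdesc} to $F'\subseteq\Omega$ and to the space $\bigoplus V_i\otimes F'$, graded by $\Z^I\times\Z^r\times\Z/2$.
\end{proof}

\section{Supergroups without homological elements}\label{s3}

In this section $V$ is a finite family over $F$. For a closed subsupergroup $\bG$ of $\bGa_F$, we write $G$ for its even part and $\fg=\fg_0\oplus\fg_1$ for its Lie superalgebra. Reductive groups need not be connected.

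We call $\bG$ \emph{linearly reductive} if its representations are semi-simple. This may be checked over $\bar F$. It holds if $G$ is reductive and $\fg\otimes\bar F$ is a product of a reductive Lie algebra and of superalgebras $\mathfrak{osp}(1|2n)$, by Djokovi\'c--Hochschild \cite{dh} and Weissauer \cite[Th. 2]{weissauer}.

Part a) of the next proposition is essentially known \cite{dh,sherman}. What we need in addition is the rationality statement b). The use of an $\mathfrak{sl}_2$-triple attached to the square of an odd element is in the spirit of \cite{eas}.

\begin{prop}\label{plie}
Suppose that $G$ is reductive. Then $\bG$ is linearly reductive in each of the following cases.\\
a) $F$ is algebraically closed and, for some maximal torus $T$ of $G$, no nonzero weight vector of $\fg_1$ is homological.\\
b) $F$ is arbitrary and no nonzero element of $\fg_1$ is homological.
\end{prop}

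\begin{proof}
We denote weight spaces by superscripts, and the Lie algebra of $T$ by $\ft$.

a) An odd vector of weight $0$ has its square in $\ft$, so $\fg_1^0=0$. If $\fg_1^\mu\ne0$, the quadratic map $u\mapsto u^2$ from $\fg_1^\mu$ to $\fg_0^{2\mu}$ has no nontrivial zero. Hence $2\mu$ is a root and $\dim\fg_1^\mu=1$. A root which is twice a weight is a long root of a component of type $C_n$, $n\ge1$. So $\fg_1$ is the sum of the standard representations $S_j$ of distinct factors $\mathfrak{sp}(2n_j)$ of $\fg_0$. By equivariance, $[S_j,S_k]=0$ for $j\ne k$, and the bracket on $S_j$ is a nonzero multiple of the isomorphism $S^2S_j\simeq\mathfrak{sp}(2n_j)$. Thus $\fg$ is the product of the $\mathfrak{osp}(1|2n_j)$ and a reductive Lie algebra.

b) We first show that $x^2$ is nilpotent for all $x\in\fg_1$. Let $x^2=s+e$ be the Jordan decomposition in $\fg_0$. Then $x$ commutes with $s$ and $e$. If $e=0$, then $x$ is homological, so $x=0$. Otherwise, the Jacobson--Morozov theorem gives an $\mathfrak{sl}_2$-triple $(e,h,f)$ over $F$ in the centraliser of $s$ in $\fg_0$. Since $[e,x]=0$, we have $x=\sum_{j\ge0}x_j$ with $[h,x_j]=jx_j$. Comparing the components of weight $0$ gives $x_0^2=s$. So $x_0$ is homological and $s=0$.

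The nilpotence of $x^2$ is a polynomial identity, so it persists over $\bar F$. We now work over $\bar F$ and choose a maximal torus. A homological element has square $0$. By a), it suffices to show that the span $\fr$ of the odd weight vectors of square $0$ vanishes.

Let $y\in\fg_1^\lambda$ with $y^2=0$. For $v\in\fg_1^{-\lambda}$, the operator $(y+tv)^2=t([y,v]+tv^2)$ is nilpotent for all $t$. So $[y,v]$ is nilpotent. As it lies in $\ft$, we get
\begin{equation}\label{eqorth}
[y,\fg_1^{-\lambda}]=0.
\end{equation}

Let $\alpha$ be a root and $a\in\fg_0^\alpha$. We claim that $u=[a,y]$ has square $0$. Note that $[u,y]=[a,y^2]=0$. Put $\mu=\lambda+\alpha$ and suppose $e=u^2\ne0$. Since $e$ is nilpotent, $2\mu$ is a root. Choose $f\in\fg_0^{-2\mu}$ such that $h=[e,f]$ is its coroot, and put $v=[u,f]$. Then $[u,v]=h$. Since $[a,v]$ has weight $-\lambda$, \eqref{eqorth} gives
\[h=[[a,y],v]=[a,[y,v]]-[y,[a,v]]=[a,[y,v]]\in[\fg_0^\alpha,\fg_0^{-\alpha}].\]
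Hence $\alpha=\pm2\mu$. If $\alpha=2\mu$, then $a$ is a multiple of $e$, and $[e,y]=[u,[u,y]]=0$ gives $u=0$. If $\alpha=-2\mu$, then $\lambda=3\mu$ and $[v,y]$ is a multiple of $e$. It commutes with $u$, so
\[0=[u,[v,y]]=[h,y]-[v,[u,y]]=3y.\]
Both cases contradict $e\ne0$, which proves the claim.

Thus $\fr$ is a $\fg_0$-submodule, and $[\fr,\fg_1]$ is an ideal of $\fg_0$. By \eqref{eqorth} this ideal meets $\ft$ trivially, so it is $0$. Therefore $\fr$ lies in the subspace $\{y\in\fg_1\mid[y,\fg_1]=0\}$. This subspace is defined over $F$ and its elements have square $0$. By hypothesis, it vanishes.
\end{proof}

\begin{prop}\label{pfull}
Let $B$ be a tensor system on $V$, and let $\bG\subseteq\bGa_F$ be the stabiliser of all its tensors. Suppose that $F$ is the field of fractions of $B(\emptyset)$, that $B^\pm(\emptyset)=F$, and that $(B^\pm,F)$ has no nonzero negligible tensor. Then\\
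a) $G$ is reductive and $B^\pm(w)=(V^w)^G$ for all $w$.\\
b) If $\bG$ is linearly reductive, $B(w)=(V^w)^{\bG}$ for all $w$.
\end{prop}

\begin{proof}
a) The system $B^\pm$ defines a rigid $F$-linear category with objects the $V^w$. As it contains the parity operators, we may replace the sign rule by the ordinary symmetry. The radicals of the endomorphism algebras of its additive hull are nilpotent ideals, hence negligible, hence $0$. So its pseudo-abelian hull is a semi-simple neutral Tannakian category. The group of its forgetful functor is $G$, and a) follows.

b) Since $G$ is reductive, $\Gamma_F/G$ is affine. By Masuoka--Zubkov \cite[Th. 0.1, Cor. 8.15 and Prop. 9.3]{mz}, the quotient sheaf $\bGa_F/\bG$ is then the spectrum of the Noetherian superalgebra $Q=F[\bGa]^{\bG}$, and $Q/\fn=F[\Gamma]^G$, where $\fn$ is the nilpotent ideal generated by the odd elements.

Let $C\subseteq Q$ be the $\Q$-span of the functions $g\mapsto\langle\phi,gz\rangle$, where $z\in B(w)$ and $\phi\in(U^w)^*$. It is a subalgebra. We claim that $C=Q$.

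The tensors of $B^\pm$ are sums of images of tensors of $B$ under $\Gamma$-equivariant maps defined over $\Q$. So the image of $C$ in $F[\Gamma]^G$ contains the functions attached to all $z\in B^\pm(w)=(V^w)^G$. These span $F[\Gamma]^G$, since $F[\Gamma]$ is spanned by the matrix coefficients of the $V^w$ and $G$ is reductive. Hence $C\to Q/\fn$ is onto.

This has two consequences. First, the nonzero elements of $B(\emptyset)$ are invertible in $C$ modulo a nilpotent ideal, hence in $C$; so $C$ is an $F$-algebra. Second, the filtration by the powers of $\fn$ shows that $Q$ is a finite $C$-module. Now $\bGa_F/\bG\to\Spec C$ is a monomorphism by the definition of $\bG$. So $Q\otimes_CQ=Q$, and $(Q/C)\otimes_C(Q/C)=0$. By Nakayama's lemma, $C=Q$.

The $\bGa$-module $\Q[\bGa]$ is projective. Indeed, it is coinduced from a module over the reductive group $\Gamma$, and coinduction from the even part agrees with induction up to a twist by a line \cite{bf}. As $\bG$ is linearly reductive, $Q$ is a direct summand of $F[\bGa]$. So it is a projective $\bGa$-module over $\Q$, and the surjection
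\[\bigoplus_{w'}\ \bigoplus_{z\in B(w')}(U^{w'})^*\longrightarrow C=Q\]
splits.

Let $y\in(V^w)^{\bG}$. It is even, since $\bG$ contains the parity operator. It defines a $\bGa$-map $(U^w)^*\to Q$, which lifts to a finite part of the above sum. Evaluating at $g=1$, we find $y=\sum u_j(z_j)$, with $z_j\in B(w_j)$ and $\bGa$-equivariant maps $u_j:U^{w_j}\to U^w$. By the first fundamental theorem, $y\in B(w)$.
\end{proof}

\section{Realisations of categories of homological origin}\label{s4}

\begin{thm}\label{tspec}
Let $B$ be a tensor system on a family $(V_i)_{i\in I}$ over $F$, and let $\sO\supseteq B(\emptyset)$ be a valuation ring of $F$ with residue field $\kappa$. Suppose that $r=0$ or that $\kappa$ is algebraically closed. Then $(B,\sO)$ has a numerical specialisation.
\end{thm}

\begin{proof}
1) \emph{$I$ is finite.} We argue by induction on $\sum\dim V_i$. If $r>0$, we may suppose $F$ algebraically closed, since this does not change $\kappa$. We may also replace $B$ by its $\sO$-span, so that $B(\emptyset)=\sO$.

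The ring $\sO_1=B^\pm(\emptyset)$ contains $\sO$, so it is a valuation ring of $F$. Let $\fm_1$ be its maximal ideal and $F_1$ its residue field. Corollary \ref{clat} gives a numerical specialisation $p$ of $(B^\pm,\sO_1)$ by graded lattices. Put $B_1=\bar p(B)$. Then $B_1(\emptyset)=\sO/\fm_1$ and $B_1^\pm=\bar p(B^\pm)$. A tensor of $B^\pm$ with negligible image is itself negligible for $\sO_1$, so its image is $0$. Thus $B_1$ satisfies the hypotheses of Proposition \ref{pfull} over $F_1$. Let $\bG$ be its stabiliser.

If $\fg_1$ contains a nonzero homogeneous homological element, Lemma \ref{lds} specialises $(B_1,F_1)$ to a system $B_2$ of smaller dimension. By induction, $(B_2,\sO/\fm_1)$ has a numerical specialisation. We conclude by applying Lemma \ref{lcomp} twice.

Otherwise, $\bG$ is linearly reductive. For $r=0$ this is Proposition \ref{plie} b). For $r>0$ the field $F_1$ is algebraically closed, and we apply Proposition \ref{plie} a) to a maximal torus of $G$ containing the torus which defines the $\Z^r$-grading. By Proposition \ref{pfull} b), $B_1$ consists of all $\bG$-invariant tensors. Taking $w=\emptyset$ gives $\sO/\fm_1=F_1$, that is, $\sO=\sO_1$. By linear reductivity, the pairing between $B_1(w)$ and $B_1(w^*)$ is perfect. So $p$ is a numerical specialisation of $(B,\sO)$.

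2) \emph{The general case.} Well-order $I$. We construct compatible numerical specialisations of the restrictions of $B$ to the initial segments of $I$, over an increasing chain of valued fields. Each condition of Definition \ref{dspec} involves finitely many letters, so at a limit ordinal we take the union. It remains to extend a numerical specialisation $(F',\sO',W,p)$ from a subset $J$ to $J\cup\{j\}$.

Choose homogeneous bases of the $W_i$, $i\in J$. Let $w$ be a word in $j,j^*$, let $w'$ be a word in the letters of $J$, and let $z\in B(ww')$. In the monomial basis $(e_\mu)$ of $W^{w'}$, write
\[(1\otimes p)z=\sum_\mu z_\mu\otimes e_\mu,\qquad z_\mu\in V^w\otimes F'.\]
The $z_\mu$ are homogeneous. To bring them to degree $0$, we introduce lines $F'\theta_0,\dots,F'\theta_r$, where $\theta_0$ has degree $(0,1)\in\Z^r\times\Z/2$ and the degrees of $\theta_1,\dots,\theta_r$ are the standard basis of $\Z^r$. Consider the tensors $z_\mu\otimes\theta$, where $\theta$ is a monomial in the $\theta_a,\theta_a^*$ of the same degree as $e_\mu$. Let $B'$ be the $\sO'$-span of all these tensors and their permutations.

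The collection of all $z_\mu$ is stable, up to sign, under products, permutations and contractions. So $B'$ is a tensor system on the finite family $(V_j\otimes F',F'\theta_0,\dots,F'\theta_r)$. By condition (1) for $p$, we have $B'(\emptyset)=\sO'$. Step 1) gives a numerical specialisation $q$ of $(B',\sO')$, over a field $F''$. We write $\equiv$ for congruence modulo its maximal ideal.

We normalise $q$ on the lines. Their images have rank $1$, by \eqref{eqdim} and because $\bar q$ preserves superdimensions. So $q$ acts on $\theta_a$ and $\theta_a^*$ by scalars $s_a,s'_a\in F''$ with $s_as'_a\equiv1$. Since $\theta_0\otimes\theta_0$ and $\theta_0^*\otimes\theta_0^*$ belong to $B'$, $s_0$ is a unit, and a change of basis makes it $1$. We make $s_1=\dots=s_r=1$ by composing $q$ with an $F''$-point of the torus of the $\Z^r$-grading. This does not affect the values of $q$ on $B'$. Now $s_a=1$ and $s'_a\equiv1$ for all $a$.

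It follows that the $q(z_\mu)$ are integral. So $q\otimes p$ satisfies (1) on $B(ww')$. Its reduction preserves the identities and commutes with the contractions in $w$.

Let $\partial$ be a contraction in $w'$, and let $y$ be a component of
\[(1\otimes p)\partial z-\partial(1\otimes p)z.\]
For a suitable monomial $\theta$, the tensor $y\otimes\theta$ lies in $B'$. We claim that it is negligible. Indeed, let $z'\in B(w^*w'')$, where $w''$ is a word in the letters of $J$, and let $\zeta\in B(w'w'')$ be the contraction of $z\otimes z'$ along $w$. Up to sign, $\langle y,z'_\nu\rangle$ is a coordinate of $p\partial\zeta-\partial p\zeta$. It lies in the maximal ideal by condition (2) for $p$. This proves the claim. Since $q$ is numerical, $q(y)\equiv0$. So $q\otimes p$ satisfies (2).

Finally, suppose that $z$ is negligible. Then so is $\zeta$. Up to sign, the numbers $\langle z_\mu,z'_\nu\rangle$ are the coordinates of $p\zeta$, and they lie in the maximal ideal because $p$ is numerical. So the $z_\mu\otimes\theta$ are negligible in $B'$, and $q(z_\mu)\equiv0$. Hence $q\otimes p$ is numerical.
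\end{proof}

\begin{thm}\label{main}
Let $\sA$ be a rigid $K$-category with a realisation $H$ over $L$. Let $\sO$ be a valuation ring of $L$ containing $K$, with residue field $\kappa$.\\
a) The category $\sA/\sN$ has a faithful realisation $\bar H$ over $\kappa$ such that $\dim\bar H^\pm(M)\le\dim H^\pm(M)$ for all $M$.\\
b) If $H$ is graded and $\kappa$ is algebraically closed, one may take $\bar H$ graded, with $\dim\bar H^\gamma(M)\le\dim H^\gamma(M)$ in each degree $\gamma$.
\end{thm}

\begin{proof}
We may suppose $\sA$ small. Let $I$ be its set of objects and put $V_M=H(M)$. A word $w$ determines an object $M^w$ with $H(M^w)=V^w$. Let $B(w)\subseteq V^w$ be the image of $\sA(\1,M^w)$. This is a tensor system with $B(\emptyset)=K$. Apply Theorem \ref{tspec}, with $r=0$ in case a), to obtain a numerical specialisation $p$.

Put $\bar H(M)=\bar W_M$. For $f:M\to N$, view $H(f)$ as a tensor in $V_N\otimes V_M^*$ and put $\bar H(f)=\bar p(H(f))$. The isomorphisms $V_M\otimes V_N\simeq V_{M\otimes N}$ and $L\simeq V_\1$ and their inverses are also tensors of $B$, and we apply $\bar p$ to them. The axioms of a tensor functor are identities formed from all these tensors by products, permutations and contractions. So they are preserved by $\bar p$, and $\bar H$ is a realisation of $\sA$ over $\kappa$.

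If $f\in\sN$, then $H(f)$ is negligible, so $\bar H(f)=0$. Since $\sN$ is the largest proper tensor ideal, it is the kernel of $\bar H$. The inequalities are \eqref{eqdim}.
\end{proof}

\begin{cor}\label{cmain}
a) If $\sA$ has a realisation over $L$, so has $\sA/\sN$. In particular, in the terminology of \cite[Def. 4.1]{kahn}, a semi-simple rigid $K$-category is neutrally of homological origin if and only if it is neutrally of homological type.\\
b) If $\sA$ has a $\Z$-graded realisation $H$ over some field, then $\sA/\sN$ has a $\Z$-graded realisation $\bar H$ over $\bar K$, with $\dim\bar H^i(M)\le\dim H^i(M)$ for all $M$ and $i$.
\end{cor}

\begin{proof}
For a), take $\sO=L$; recall that $\sN=0$ in a semi-simple category. For b), we may suppose $L$ algebraically closed. By the extension theorem for places, it has a valuation ring which contains $\bar K$ and has residue field $\bar K$. Apply Theorem \ref{main} b). The inequalities force the parity of $\bar H^i(M)$ to be that of $i$.
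\end{proof}

\begin{rk}\label{rmult}
The results of \cite{kahn} quoted in the introduction follow. Let $M\in\sA/\sN$, and let $A_i$ be the simple factors of the semi-simple algebra $\End(M)$. The multiplicities $\mu_i(M)$ are the central scalars such that $\tr(f)=\sum\operatorname{Trd}_{A_i}(\mu_i(M)f_i)$. On the other hand, $\tr(f)$ is the supertrace of $\bar H(f)$. By the independence of characters, $\mu_i(M)=m^+-m^-$, where $m^\pm$ is the multiplicity in $\bar H^\pm(M)\otimes\bar L$ of any given simple $A_i\otimes\bar L$-module. If $L=K$ and $\End(M)$ is a division algebra of index $d(M)$, then $\bar H^\pm(M)$ are free modules over it, so $d(M)$ divides $\mu(M)$.
\end{rk}

\section{Application: numerical motives}

Let $\sM_\num(k)$ be the category of pure motives over a field $k$ modulo numerical equivalence, with rational coefficients. It is abelian and semi-simple \cite{jannsen}. We understand Weil cohomologies in the sense of \cite[3.3.1.1]{andre}; the Lefschetz theorems are not among the axioms.

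\begin{thm}\label{mot}
Let $H$ be a Weil cohomology over $k$ with coefficients in $L$.\\
a) $\sM_\num(k)$ has a super fibre functor over $L$. In particular it has one over $\Q_l$ for every prime $l\ne\operatorname{char}k$.\\
b) If $k\subseteq\C$, there is an affine supergroup scheme $\bG$ over $\Q$, with parity element $\epsilon$, such that $\sM_\num(k)\simeq\Rep_\Q(\bG,\epsilon)$.\\
c) There is a Weil cohomology $\bar H$ over $k$, with coefficients in $\bar\Q$, whose homological equivalence is numerical equivalence, and such that
\[\dim\bar H^i(X)\le\dim H^i(X)\]
for every smooth projective $X$ and every $i$. Equality holds if $X$ satisfies the sign conjecture for $H$.
\end{thm}

\begin{proof}
Let $\sA$ be the category of motives modulo $H$-equivalence. Then $\sM_\num(k)$ is the pseudo-abelian hull of $\sA/\sN$. Realisations extend to this hull, and are exact by semi-simplicity. So a) follows from Corollary \ref{cmain} a). For b), apply a) to Betti cohomology and use super-Tannakian duality \cite[8.19]{del90}.

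For c), let $\bar H$ be given by Corollary \ref{cmain} b), and view it as a tensor functor on Chow motives. By the inequalities, it sends the Lefschetz motive to a line in degree $2$. Likewise $\bar H^i(X)=0$ for $i\notin[0,2\dim X]$, and the extreme groups are lines if $X$ is geometrically connected. Such a functor is a Weil cohomology \cite[4.2.5.1]{andre}. Its kernel is the ideal of numerically trivial correspondences.

If the sign conjecture holds for $X$, then $h(X)=h^+\oplus h^-$ in $\sA$, with $H(h^+)$ even and $H(h^-)$ odd. The same then holds for $\bar H(h^\pm)$. Their dimensions are $|\chi(h^\pm)|=\dim H(h^\pm)$, so all the inequalities are equalities.
\end{proof}

\begin{rk}
The construction depends on choices. We do not prove that $\bar H$ satisfies the Lefschetz theorems, nor that the supergroup in b) is purely even. In particular, no standard conjecture for $H$ itself is claimed.
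\end{rk}

\section{Examples}

The first example shows that the hypothesis on $\kappa$ in Theorem \ref{main} b) cannot be dropped. It applies to $\Q$, $\R$ and $\Q_l$. It also shows that the inequalities of that theorem may have to be strict.

\begin{prop}\label{counter}
If $K$ has a quadratic extension $E=K(\sqrt d)$, there is a rigid $K$-category $\sA$ with a $\Z$-graded realisation over $K$ such that $\sA/\sN$ has none.
\end{prop}

\begin{proof}
Let $U$ be the sum of three lines in degrees $-1,0,1$, with a nondegenerate supersymmetric form of degree $0$. Give $M=U\otimes_KE$ the product of this form and the norm form of $E$. Multiplication by $\sqrt d$ is a skew-adjoint endomorphism $j$ of $M$. Let $\sA$ be the pseudo-abelian hull of the additive $K$-linear tensor category generated by $M$, $j$, the form and its inverse. It comes with a $\Z$-graded realisation over $K$. The morphisms between tensor powers of $M$ are spanned by Brauer diagrams whose strands are labelled by $1$ or $j$.

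Over $E$, the eigenspaces of $j$ give $M=N\oplus N^*$, with $N$ isotropic and $\chi(N)=-1$. The algebra $\End(N^{\otimes2})$ is spanned by the identity and the symmetry. So $S^2N$ has only scalar endomorphisms, and $\chi(S^2N)=0$. Hence $S^2N$ vanishes modulo $\sN(\sA_E)=\sN\otimes E$.

Let $\bar H$ be a $\Z$-graded realisation of $\sA/\sN$ over $K$. After extension to $E$, it sends $N$ to an odd line. So $\bar H(M)$ is odd of dimension $2$. Through $j$ it is a graded $E$-vector space of dimension $1$, hence lies in a single odd degree $n$. But $M$ is self-dual, so $n=-n$, a contradiction.
\end{proof}

The second example shows that the conclusion of Corollary \ref{cmain} a) is strictly stronger than the integrality and divisibility properties of Remark \ref{rmult}. Take $K=\R$. The Mathieu group $M_{10}$ is a non-split extension of $\Z/2$ by the alternating group $A_6$. Let $\mathcal T$ be the category of finite-dimensional complex vector spaces with an action of $M_{10}$ in which $A_6$ acts linearly and the other elements act antilinearly. It is a semi-simple Tannakian category over $\R$. A realisation over $\R$ would be a fibre functor and would split the extension, so there is none.

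Nevertheless $d(S)$ divides $\mu(S)$ for every simple object $S$. Only the case where $\End(S)$ is the quaternion algebra needs an argument. Then $S=W\otimes\C^2$, where $W$ is an irreducible $A_6$-module, and $\mu(S)=\dim W$. An element $a\notin A_6$ acts as $J\otimes J'$, with $J,J'$ antilinear and $J'^2=-1$. So $J^2=-a^2$ on $W$. Now $\det J^2>0$, and $\det(a^2\mid W)=1$ since $A_6$ is perfect. Thus $\dim W$ is even.

By Corollary \ref{cmain} a), $\mathcal T$ is not the numerical quotient of any category with a real realisation, although its multiplicities satisfy both conditions.

\end{document}
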